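\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\pl}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\so}{\mathcal O}
\newcommand{\frb}{\mathfrak b}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\HH}{\mathbb H}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theostar}{Theorem}
\renewcommand{\thetheostar}{\Alph{theostar}}
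\newtheorem{corstar}[theostar]{Corollary}
\numberwithin{equation}{section}

\title{Analytic torsion and homology growth for hyperbolic three--manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the regularised analytic torsion of a finite-volume hyperbolic three--manifold with strongly acyclic coefficients, up to an error controlled by the thin part. This gives a necessary and sufficient condition for it to approximate the $L^2$-torsion along a Benjamini--Schramm convergent sequence.

We also bound the denominators of Eisenstein classes, and deduce that for these coefficients the torsion in the first homology of congruence subgroups of Bianchi groups grows at exactly the conjectured rate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Torsion homology of Bianchi groups}

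Let $G=\SL_2(\CC)$ and let $\rho$ be its representation on
\[
V=V(n_1,n_2)=\sym^{n_1}(\CC^2)\otimes\sym^{n_2}(\overline{\CC^2}),\qquad n_1\neq n_2 .
\]
These are the irreducible \emph{strongly acyclic} representations of N.~Bergeron and A.~Venkatesh \cite{BV}. Put
\[
a=\frac{n_1+n_2+2}2,\qquad b=\frac{|n_1-n_2|}2,\qquad m=\min(n_1,n_2)=a-b-1 .
\]
With determinants taken over $\CC$, the $L^2$-torsion per unit volume is
\[
t^{(2)}(V)=-\frac1{6\pi}\left(a^3-b^3+3ab(a-b)\right)<0 .
\]
Let $F$ be an imaginary quadratic field. The $\so_F$-span $L_F\subset V$ of the monomials is a lattice preserved by the Bianchi group $\SL_2(\so_F)$. The nonuniform case of the conjecture of \cite{BV} (see \cite{Ra19,MR2}) predicts that, for congruence subgroups $\Gamma_n$ and $M_n=\Gamma_n\bs\HH^3$,
\begin{equation}\label{conj}
\lim_{n\to\infty}\frac{\log|H_1(\Gamma_n;L_F)_\tors|}{\vol M_n}=-2t^{(2)}(V).
\end{equation}

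For cusp-uniform sequences of torsion-free subgroups of one Bianchi group, J.~Raimbault \cite{Ra19} proved that the upper limit is at most the predicted value. Exponential growth for some sequences is due to J.~Pfaff \cite{Pf14} and to Raimbault. The best lower bound we know, due to W.~M\"uller and F.~Rochon \cite{MR2}, is half the predicted value. There are two obstacles to \eqref{conj}: the approximation theorem for analytic torsion carries hypotheses which fail for some congruence sequences, and the regulator of the Eisenstein cohomology has not been controlled. We remove both.

\subsection{Approximation for regularised analytic torsion}

A sequence $M_n$ of finite-volume hyperbolic three--manifolds is \emph{BS-convergent} to $\HH^3$ if for every $R$ the $R$-thin part of $M_n$ has volume $o(\vol M_n)$. Choose a height function at each cusp. The horosphere of height one then defines a lattice $\Lambda_j\subset\CC$, with successive minima $\alpha_1\le\alpha_2$, and the regularised analytic torsion $T_R(M;V)$ is defined.

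The main theorem of \cite{Ra12} is that $\log T_R(M_n;V)/\vol M_n\to t^{(2)}(V)$ for BS-convergent sequences with normalised heights, under three further hypotheses: the systoles are bounded below; $\sum_j(\alpha_2(\Lambda_j)/\alpha_1(\Lambda_j))^2=o(\vol M_n)$; and the intertwining operators satisfy a bound near the origin. For covers of a fixed orbifold, M\"uller and Pfaff \cite{MP} dispensed with the third, keeping a restriction on cusp shapes. The closed case, with systoles bounded below, is in \cite{7S}.

Call a cusp \emph{essential} if its stabiliser acts unipotently on $V$. This can fail only when $n_1-n_2$ is odd and the stabiliser has an element of trace $-2$. For a primitive closed geodesic $\gamma$ of length $\ell(\gamma)$, let $\zeta_\gamma$ be the eigenvalue of modulus $<1$ of its holonomy in $G$, and put
\[
w_V(\gamma)=\mathbf 1_{b\in\ZZ}\,\frac{m+1}2\log\frac1{\ell(\gamma)}+2\sum_{i=0}^m\ \sum_{\substack{j\in b+\ZZ\\0<j\le b+i}}\log\frac1{|1-\zeta_\gamma^{2j}|}.
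\]

\begin{theostar}\label{A}
For every small enough $\eps_0>0$ there are $c,C>0$, depending only on $V$ and $\eps_0$, with the following property. For every torsion-free lattice $\Gamma\subset G$ and all height functions on $M=\Gamma\bs\HH^3$,
\[
\Bigl|\log T_R(M;V)-t^{(2)}(V)\vol M+(m+1)\sum_{j\ \mathrm{essential}}\log\alpha_1(\Lambda_j)+\sum_{\ell(\gamma)<\eps_0}w_V(\gamma)\Bigr|\le C\int_Me^{-c\inj_xM}dx .
\]
The last sum is over unoriented primitive closed geodesics.
\end{theostar}

\begin{corstar}\label{B}
Let $M_n$ be BS-convergent to $\HH^3$, with heights such that $\sum_j|\log\alpha_1(\Lambda_j)|=o(\vol M_n)$. Then $\limsup\log T_R(M_n;V)/\vol M_n\le t^{(2)}(V)$, and
\[
\frac{\log T_R(M_n;V)}{\vol M_n}\longrightarrow t^{(2)}(V)\quad\Longleftrightarrow\quad\sum_{\ell(\gamma)<\eps_0}w_V(\gamma)=o(\vol M_n).
\]
This condition is implied by $\sum_{\ell(\gamma)<\eps_0}\log(1/\ell(\gamma))=o(\vol M_n)$, and is equivalent to it when $n_1-n_2$ is even.
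\end{corstar}

Thus no hypothesis on cusp shapes or intertwining operators is needed, and the hypothesis on systoles is replaced by the optimal one. The latter is not automatic, since a long Dehn filling of a single cusp makes $\log(1/\ell)$ arbitrarily large.

\subsection{Homology growth}

Let $\Gamma(N)\subset\SL_2(\so_F)$ be the principal congruence subgroup of level $N$. In the next theorem the field may vary.

\begin{theostar}\label{C}
Let $\Gamma_n$ be torsion-free congruence subgroups of Bianchi groups $\SL_2(\so_{F_n})$, with $\vol M_n\to\infty$. Let $L_n$ be $\Gamma_n$-invariant lattices with $k_0L_{F_n}\subset L_n\subset k_0^{-1}L_{F_n}$ for a fixed integer $k_0\ge1$. Then
\[
\lim_{n\to\infty}\frac{\log|H_1(\Gamma_n;L_n)_\tors|}{\vol M_n}=\lim_{n\to\infty}\frac{\log|H^2(\Gamma_n;L_n)_\tors|}{\vol M_n}=-2t^{(2)}(V).
\]
If the field is fixed, the rate of convergence is $O((\vol M_n)^{-\delta})$ for some $\delta>0$.
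\end{theostar}

In a fixed lattice we can also allow torsion, and so include the groups $\Gamma_0(\mathfrak n)$.

\begin{theostar}\label{D}
Let $n_1-n_2$ be even. Let $\Gamma_0\subset\PSL_2(\CC)$ be a lattice preserving a lattice $L\subset V$ commensurable with $L_F$. Let $\Gamma_n$ be pairwise distinct subgroups of $\Gamma_0$, each containing the image of some $\Gamma(N)\subset\SL_2(\so_F)$. Then $\log|H_1(\Gamma_n;L)_\tors|/\vol M_n\to-2t^{(2)}(V)$.
\end{theostar}

For example, for the adjoint representation the limit is $13/(3\pi)$.

\subsection{Outline of the proofs}

For Theorem \ref{A} we do not use the spectral side of the trace formula. The spectral gap also holds on quotients by elementary groups. Finite propagation speed, used as in \cite{CGT}, therefore lets us replace each cusp or tube by its elementary model for all times at once. The models are then evaluated with Dedekind's eta function.

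For Theorem \ref{C} we apply the Cheeger--M\"uller theorem of \cite{MR1} and estimate the regulator. We write down Eisenstein cocycles whose values are products of Eisenstein--Kronecker numbers. These span the cohomology and have polynomially bounded denominators. The regulator is then bounded by the norm of a single determinant.

Theorem \ref{D} follows by combining an upper bound, in the manner of T.~L\^e \cite{Le}, with Theorem \ref{C} for a subgroup of bounded index.

\subsection{Remarks}

\subsubsection{Related work}
For trivial coefficients our cocycles are those of R.~Sczech \cite{Sc} and H.~Ito \cite{Ito}, and R.~Branchereau \cite{Br} used them to bound denominators of Eisenstein classes. Eisenstein classes with coefficients are studied in \cite{Ha,BCG,KS,Du}. What we need is a bound which is uniform in the level and the field. That such integrality statements would give \eqref{conj} for cusp-uniform sequences was pointed out in \cite{Ra19}. T.~Berland \cite{Be} obtains error terms for principal congruence subgroups with rationally acyclic coefficients, where there is no regulator. The behaviour of torsion under Dehn filling is studied in \cite{MFP}.

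\subsubsection{What is not proved}
We say nothing about $n_1=n_2$, in particular about trivial coefficients, nor about the homology of noncongruence subgroups. Groups with torsion are treated only in a fixed lattice and for $n_1-n_2$ even. Theorem \ref{D}, unlike the other results, uses B.~Wa\ss ermann's preprint \cite{Wa}.

\subsubsection{Conventions}
Complex conjugation exchanges $n_1$ and $n_2$, so we assume $n_1>n_2$. Implied constants, and the constants $c,C>0$, depend only on $V$, $\eps_0$ and $k_0$. We use coordinates $(z,y)\in\CC\times\RR_{>0}$ on $\HH^3$, and write $n(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $n^-(z)$ for its transpose.

\section{Analytic torsion and the thin part}

\subsection{Regularised torsion}

Let $\Gamma'\subset G$ be discrete and torsion-free, and $X=\Gamma'\bs\HH^3$. Let $\Delta^p[X]$ be the Laplacian on $p$-forms with coefficients in $V$, for the admissible metric. Its spectrum lies in $[\lambda_0,\infty)$, where $\lambda_0>0$ depends only on $V$. This is \cite[Lemma 4.1]{BV}; the bound holds in each irreducible unitary representation of $G$, so $X$ may have infinite volume. We have
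\[
\theta_X(t,x):=\frac12\sum_p(-1)^pp\,\tr e^{-t\Delta^p[X]}(x,x)=\sum_{\gamma\in\Gamma'}h_t(x,\gamma).
\]
Here $h_t(g\,\mathrm{SU}(2),\gamma)=h_t(g^{-1}\gamma g)$, and $h_t$ is the corresponding combination of traces of heat kernels on $G$.

For $M$ of finite volume, let $\Theta(t)$ be the constant term, as $Y\to\infty$, of the integral of $\theta_M(t,\cdot)$ over $M$ truncated at height $Y$. By definition \cite{Ra12,MP},
\[
\log T_R(M;V)=\mathcal M[\Theta],\qquad\text{where }\ \mathcal M[f]=\frac d{ds}\Bigl(\frac1{\Gamma(s)}\int_0^\infty f(t)t^{s-1}dt\Bigr)_{s=0}
\]
is defined by meromorphic continuation. Also $t^{(2)}(V)=\mathcal M[h_t(1)]$. If the integral converges absolutely near $s=0$, then $\mathcal M[f]=\int_0^\infty f(t)\,dt/t$.

\subsection{Locality of the heat kernel}

Put $\nu(x)=|\{\gamma\in\Gamma':d(x,\gamma x)\le2\}|$.

\begin{lem}\label{local}
Let $\delta\ge\eps_0$ and $t>0$.
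\begin{enumerate}
\item If $\Gamma''\subset\Gamma'$ is a subgroup and $d(x,\gamma x)\ge\delta$ for all $\gamma\in\Gamma'-\Gamma''$, then
\[
\Bigl|\sum_{\gamma\in\Gamma'-\Gamma''}h_t(x,\gamma)\Bigr|\ll\nu(x)\,e^{-c(t+\delta^2/t)}.
\]
\item If $d(x,\gamma x)=\delta$, then $|h_t(x,\gamma)|\ll e^{-\delta}e^{-c(t+\delta^2/t)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\|\phi\|=\sup_{\lambda\ge\lambda_0}(1+\lambda)^2|\phi(\lambda)|$. On $\HH^3$ we have the elliptic estimate
\[
|f(x)|\ll\|f\|_{L^2(B(x,1))}+\|\Delta f\|_{L^2(B(x,1))} .
\]
The ball $B(x,1)$ maps to $X$ with multiplicity at most $\nu(x)$. Applying the estimate in both variables gives the first of the bounds
\begin{equation}\label{kernel}
|\phi(\Delta[X])(x,x)|\ll\nu(x)\|\phi\|,\qquad|\phi(\Delta[\HH^3])(x,x')|\ll e^{-d(x,x')}\|\phi\| .
\end{equation}
For the second, $f=\phi(\Delta)(x,\cdot)$ satisfies $\|f\|_2+\|\Delta f\|_2\ll\|\phi\|$, and $|f|$ is radial. A sphere of radius $r$ contains the centres of $\gg e^{2r}$ disjoint unit balls, and we sum the squared elliptic estimate over them.

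Fix an even smooth $\chi$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$, and set
\[
\phi_t(\xi^2)=\int_\RR\bigl(1-\chi(u/\delta)\bigr)\frac{e^{-u^2/4t}}{\sqrt{4\pi t}}\cos(u\xi)\,du .
\]
Four integrations by parts give $\|\phi_t\|\ll e^{-c\delta^2/t}$. By finite propagation speed, the kernel of $e^{-t\Delta}-\phi_t(\Delta)$ on $\HH^3$ vanishes at distance $\ge\delta$.

The sum in (1) is the difference between $\theta_X$ and $\theta_{\Gamma''\bs\HH^3}$. Neither it nor the quantity in (2) changes if $e^{-t\Delta}$ is replaced by $\phi_t(\Delta)$. So \eqref{kernel} gives both bounds with $e^{-c\delta^2/t}$ as last factor. For $t\ge1$ we may instead apply \eqref{kernel} to $e^{-t\lambda}$, and get the last factor $e^{-\lambda_0t}$. The geometric mean of the two gives the lemma.
\end{proof}

We will use it together with the estimate, uniform for $|s|\le1$,
\begin{equation}\label{mellin}
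\int_0^\infty e^{-c(t+\delta^2/t)}|t^{s-1}|\,dt\ll e^{-c\delta}.
\end{equation}

\subsection{Cusps and tubes}

Fix a Margulis constant $\eps<1$. We let $U$ range over those components of $\{\inj<\eps/2\}\subset M$ which are cusps, or tubes around a geodesic of length $\ell<\eps_0$. Let $\Gamma_U$ be the corresponding maximal elementary subgroup and $X_U=\Gamma_U\bs\HH^3\supset U$. Let $T_u\subset X_U$ be the torus at signed distance $u$ from $\pl U$, with $u>0$ outside $U$.

For $\gamma\in\Gamma_U$ and $x$ above $T_u$, put $s_\gamma(u)=\sinh(d(x,\gamma x)/2)$. In a cusp, $s_\gamma(u)=e^us_\gamma(0)$. In a tube of radius $R$, if $\gamma$ has complex length $\ell'+i\vartheta'$ and $r=R+u$, then
\begin{equation}\label{disp}
s_\gamma(u)^2=\sinh^2(\ell'/2)\cosh^2r+\sin^2(\vartheta'/2)\sinh^2r .
\end{equation}

Let $\Lambda_U$ be the cusp lattice or, for a tube whose core has complex length $\mu=\ell+i\vartheta$, the lattice $\ZZ\mu+2\pi i\ZZ$. In the second case $\alpha_1\alpha_2\asymp\ell$, so $\alpha_1\ll\sqrt\ell$. All displacements on $\pl U$ are at least $\eps$, so \eqref{disp} gives $\alpha_1\cosh R\gg1$. We take $\eps_0<\eps$ so small that this forces $R\ge1$. Since $\vol U=\pi\ell\sinh^2R$, we get
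\begin{equation}\label{volU}
\vol U\gg\alpha_2(\Lambda_U)/\alpha_1(\Lambda_U)\ge1 .
\end{equation}
The same holds for a cusp, where the shortest translation on $\pl U$ has length $\asymp1$.

\begin{lem}\label{tori}
We have $\operatorname{area}(T_u)\ll e^{2u}\vol U$. For $x$ above $T_u$, and with $\nu$ defined using $\Gamma$,
\[
\sum_{\gamma\in\Gamma_U-\{1\}}e^{-(1+c)d(x,\gamma x)}\ll e^{-(2+2c)u}\quad(u\ge0),\qquad\nu(x)\ll e^{-2u}\quad(u\le0).
\]
\end{lem}

\begin{proof}
The first claim is clear, as in a tube the area is $\pi\ell\sinh2r$.

Orbits on the lift of $T_0$ are $\eps$-separated. For $S\ge1$, the points $x'$ of this lift with $\sinh(d(x,x')/2)\le S$, where $x$ is a given point of it, form a set of area $\ll S^2$; for a tube this follows from \eqref{disp}. Hence
\[
|\{\gamma\in\Gamma_U:s_\gamma(0)\le S\}|\ll S^2 .
\]
Moreover $s_\gamma(0)\gg1$ for $\gamma\ne1$, and $s_\gamma(u)\asymp e^us_\gamma(0)$, provided $r\ge1$ in the case of a tube. As $e^{-d(x,\gamma x)}\le s_\gamma(u)^{-2}$, the bound on the sum follows.

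The same count shows that $\ll e^{-2u}$ elements of $\Gamma_U$ move $x$ by at most $2$. (If $r<1$, move $x$ to $r=1$ and replace $2$ by $4$.) An element outside $\Gamma_U$ moves the lift of $U$ off itself, so it contributes to $\nu(x)$ only if $|u|\le2$. In that case $\nu(x)\ll1$, by comparison with a point of $T_0$.
\end{proof}

\subsection{Reduction to the elementary models}

Let
\[
\Theta_U(t)=\int_{X_U}\ \sum_{\gamma\in\Gamma_U-\{1\}}h_t(x,\gamma)\,dx ,
\]
where for a cusp we take the constant term of the integral over $\{y\le Y\}$.

\begin{prop}\label{reduction}
We have $\log T_R(M;V)=t^{(2)}(V)\vol M+\sum_U\mathcal M[\Theta_U]+O\left(\int_Me^{-c\inj_xM}dx\right)$.
\end{prop}

\begin{proof}
Let $r_t(x)$ be the sum of $h_t(x,\gamma)$ over $\Gamma-\Gamma_U$ if $x\in U$, and over $\Gamma-\{1\}$ if $x$ lies in no $U$. Then
\[
\Theta(t)=h_t(1)\vol M+\sum_U\Theta_U(t)+\int_Mr_t(x)\,dx-\sum_U\int_{X_U-U}\ \sum_{\gamma\in\Gamma_U-\{1\}}h_t(x,\gamma)\,dx .
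\]
We integrate the absolute values of the last two integrands against $|t^{s-1}|dt$, using Lemma \ref{local} and \eqref{mellin}.

Outside the $U$ we have $\nu(x)\ll1$ and may take $\delta=2\inj_xM\ge\eps_0$. This contributes $\ll\int_Me^{-c\inj_xM}dx$. On $T_u\subset U$ we may take $\delta=\max(\eps,|u|)$, so by Lemma \ref{tori} the contribution of $U$ is
\[
\ll\vol U\int_{-\infty}^0e^{2u}e^{-2u}e^{cu}du\ll\vol U .
\]
By Lemmas \ref{local}(2) and \ref{tori}, the contribution of $X_U-U$ is $\ll\vol U\int_0^\infty e^{2u}e^{-(2+2c)u}du\ll\vol U$. Finally $\sum_U\vol U\ll\int_Me^{-c\inj_xM}dx$.
\end{proof}

\subsection{Evaluation of the models}

For $\mu=\ell+i\vartheta$ let $g_\mu=\operatorname{diag}(e^{\mu/2},e^{-\mu/2})$. We recall the Abel transform of $h_t$ (see \cite{Mu} and \cite[Section 5]{BV}):
\begin{equation}\label{abel}
H_t(\mu):=e^\ell\int_\CC h_t(g_\mu n(z))\,dz=\frac{e^{-\ell^2/4t}}{\sqrt{4\pi t}}\left(e^{-b^2t}\cos a\vartheta-e^{-a^2t}\cos b\vartheta\right).
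\end{equation}
Indeed, the Fourier transform of $H_t$ is the trace of $h_t$ on the principal series. By Kuga's lemma the Laplacian acts by $\xi^2-k^2+a^2+b^2$ on the representation induced from $e^{ik\vartheta+i\xi\ell}$. The multiplicities are given by the character of $\frac12\sum(-1)^pp\,(\wedge^p\RR^3\otimes V)$ at $g_{i\vartheta}$, which is
\[
-2\sin\tfrac{(n_1+1)\vartheta}2\,\sin\tfrac{(n_2+1)\vartheta}2=\cos a\vartheta-\cos b\vartheta .
\]

We also need Dedekind's function $\eta$. If a lattice is similar to $\ZZ+\tau\ZZ$, then
\begin{equation}\label{eta}
\log\left((\operatorname{Im}\tau)^{1/4}|\eta(\tau)|\right)=O(\alpha_2/\alpha_1),
\end{equation}
because the left-hand side is $\SL_2(\ZZ)$-invariant and we may take $\tau$ reduced.

\begin{lem}\label{cusp}
If $U$ is a cusp with lattice $\Lambda$, then $\mathcal M[\Theta_U]=-(m+1)\log\alpha_1(\Lambda)+O(\vol U)$ if it is essential, and $\mathcal M[\Theta_U]=O(\vol U)$ otherwise.
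\end{lem}

\begin{proof}
The elements of $\Gamma_U$ are $\pm n(v)$ with $v\in\Lambda$. The signs act on $V$ through a character $\chi$ of $\Lambda$, which is trivial exactly for essential cusps. Put $A=\covol\Lambda$. As $h_t(n(z))$ depends only on $|z|$, the substitution $r=|v|/y$ turns the integral over $\{y\le Y\}$ into
\[
\int_0^\infty r\,h_t(n(r))\ A\sum_{0<|v|\le rY}\frac{\chi(v)}{|v|^2}\ dr .
\]
By Kronecker's first limit formula, $A\sum_{0<|v|\le S}|v|^{-2}=2\pi\log S+\kappa(\Lambda)+o(1)$, where, with $\gamma_E$ Euler's constant,
\[
\frac{\kappa(\Lambda)}{2\pi}=\gamma_E-\log2-\tfrac12\log A-2\log\left((\operatorname{Im}\tau)^{1/4}|\eta(\tau)|\right)=-\log\alpha_1(\Lambda)+O(\vol U).
\]
The last step uses \eqref{eta} and \eqref{volU}. For trivial $\chi$, dominated convergence gives
\[
\Theta_U(t)=\frac{\kappa(\Lambda)}{2\pi}H_t(0)+\int_\CC\log|z|\,h_t(n(z))\,dz .
\]
The last term depends only on $V$, so it contributes $O(1)$. From \eqref{abel}, $\mathcal M[H_t(0)]=a-b=m+1$.

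For nontrivial $\chi$, write $\chi=2\cdot\mathbf 1_{\ker\chi}-1$. Then $2\pi\Theta_U(t)=(\kappa(\ker\chi)-\kappa(\Lambda))H_t(0)$. The minima of $\ker\chi$ and $\Lambda$ agree up to a factor $2$, so this coefficient is $O(\vol U)$.
\end{proof}

\begin{lem}\label{tube}
If $U$ is a tube with core $\gamma$, then $\mathcal M[\Theta_U]=-w_V(\gamma)+O(\vol U)$.
\end{lem}

\begin{proof}
Conjugate $\gamma$ to $g_\mu$, and put $q=e^{-\mu}$ and $q^j=\zeta_\gamma^{2j}$. Integrating over $\{1\le y\le e^\ell\}$, we find that $\gamma^n$ contributes $\ell H_t(n\mu)/|2\sinh(n\mu/2)|^2$ to $\Theta_U(t)$. Since $\int_0^\infty(4\pi t)^{-1/2}e^{-\ell^2/4t-b^2t}dt/t=e^{-b\ell}/\ell$, we get
\[
\mathcal M[\Theta_U]=2\sum_{n\ge1}\frac{e^{-bn\ell}\cos an\vartheta-e^{-an\ell}\cos bn\vartheta}{n\,|2\sinh(n\mu/2)|^2}
=2\operatorname{Re}\sum_{i=0}^m\sum_{n\ge1}\frac{q^{n(b+1+i)}}{n(1-q^n)}\,e^{-(m-2i)n\ell}.
\]
For the second equality, multiply numerator and denominator on the right by $1-\bar q^n$; the sum over $i$ then telescopes.

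Deleting the factor $e^{-(m-2i)n\ell}$ changes a numerator by $O(n\ell e^{-n\ell})$. Now $|1-q^n|\gg\min(1,|v|)$, where $v$ is a shortest element of $n\mu+2\pi i\ZZ$. Also $\Lambda_U$ has $\ll(S/\alpha_1)^2$ nonzero points of modulus at most $S$. So the total change is
\[
\ll\ell\sum_{n\ge1}\frac{e^{-n\ell}}{|1-q^n|}\ll1+\ell\sum_{v\in\Lambda_U,\ 0<|v|\le1}\frac1{|v|}\ll1+\frac\ell{\alpha_1^2}\ll\vol U .
\]
Expanding $(1-q^n)^{-1}$, we obtain
\[
\mathcal M[\Theta_U]=-2\sum_{i=0}^m\ \sum_{j\in b+1+i+\NN}\log|1-q^j|+O(\vol U).
\]
Apply \eqref{eta} to $\tau=i\mu/2\pi$ and to $\tau/2$. It gives
\[
\sum_{j\ge1}\log|1-q^j|=\tfrac14\log(1/\ell)+O(\vol U),\qquad\sum_{j\in\frac12+\NN}\log|1-q^j|=O(\vol U).
\]
Removing the terms with $j\le b+i$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{A} and Corollary \ref{B}}

The theorem follows from Proposition \ref{reduction} and Lemmas \ref{cusp} and \ref{tube}.

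In a BS-convergent sequence the error term is $o(\vol M_n)$. By \eqref{volU}, so is the number of geodesics shorter than $\eps_0$. Since $\ell\ll|1-\zeta_\gamma^{2j}|\le2$, we have
\[
\mathbf 1_{b\in\ZZ}\,\tfrac{m+1}2\log(1/\ell)-C\le w_V(\gamma)\le C\log(1/\ell),
\]
and the corollary follows. \qed

\section{Integrality of Eisenstein classes}

\subsection{Statement}\label{setup}

Let $F\subset\CC$ have discriminant $-D$ and ring of integers $\so$. Let $\Gamma$ be torsion-free with $\Gamma(N)\subset\Gamma\subset\SL_2(\so)$, let $h$ be its number of cusps, and put
\[
P=Ne^{\sqrt D}.
\]
The class number satisfies $h_F\ll\sqrt D\log D$, so $h\le P^{O(1)}$.

Fix a set $\mathcal B$ of integral ideals of norm at most $\sqrt D$ representing the ideal classes. The \emph{content} of a vector of $F^2$ is the ideal generated by its coordinates. Represent the $j$th cusp by a vector $v_j$ with content $\frb_j\in\mathcal B$. Choose $g_j\in\SL_2(F)$ with first column $v_j$ and second column in $\frb_j^{-1}\so^2$. We transport this cusp to $\infty$ by $g_j^{-1}$ and use the height $y$ there. Then
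\begin{equation}\label{lattices}
N\so\subset\Lambda_j\subset\frb_j^{-2},\qquad\Nm(\frb_j)\,g_j^{\pm1}\in M_2(\so).
\end{equation}

Let $e_1,e_2$ be the standard basis of $\CC^2$. Put $f=e_2+ze_1$ and $\bar f=\bar e_2+\bar z\bar e_1$, and define the closed $V$-valued forms
\[
\omega=f^{n_1}\bar e_1^{\,n_2}\,dz,\qquad\omega'=e_1^{n_1}\bar f^{\,n_2}\,d\bar z .
\]
They are invariant under all $n(z)$. On the torus $T_j$ of an essential cusp they form an orthogonal basis of $H^1(T_j;V)$, and $H^1_-(T_j;V)=\CC\omega$ in the notation of \cite{MR1,MR2}. The other tori have no cohomology with coefficients in $V$.

Let $h'$ be the number of essential cusps. For $\xi\in H^1(\Gamma;V)$ let $\beta_j(\xi)$ be the coefficient of $\omega$ in the restriction of $\xi$ to $T_j$. By Harder's theory (see \cite[Section 2]{MR2}), $H^0(\Gamma;V)=0$ and there are isomorphisms
\begin{equation}\label{harder}
\beta=(\beta_j):H^1(\Gamma;V)\to\CC^{h'},\qquad H^2(\Gamma;V)\to\bigoplus_jH^2(T_j;V).
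\end{equation}
The aim of this section is the following estimate.

\begin{prop}\label{regulator}
The lattice $\mathcal L=\beta(H^1(\Gamma;L_F))\subset\CC^{h'}$ satisfies $|\log\covol\mathcal L|\ll h\log P$.
\end{prop}

\subsection{Eisenstein--Kronecker numbers}

Let $\Omega$ be a twelfth root of the discriminant $\Delta=g_2^3-27g_3^2$ of the lattice $\so$. Say that a function $\psi:F^r\to\ZZ$ has \emph{level} $n$ if it is supported on $n^{-1}\so^r$ and periodic under $n\so^r$. For $r=1$, $k\ge0$ and $j\ge1$, put
\[
S_{k,j}(\psi)=\frac{(2\pi/\sqrt D)^k}{\Omega^{k+j}}\sum_{w\ne0}\psi(w)\frac{\bar w^k}{w^j}|w|^{-s}\Big|_{s=0},
\]
the value being taken by analytic continuation. The next lemma is a quantitative form of Damerell's theorem.

\begin{lem}\label{damerell}
There is an integer $C=C(k,j)$ such that, for $\psi$ of level $n$, the number $(CnD)^CS_{k,j}(\psi)$ is an algebraic integer, and every conjugate of $S_{k,j}(\psi)$ has modulus at most $(ne^{\sqrt D})^C\max|\psi|$.
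\end{lem}

\begin{proof}
Let $K_{k,j}(z)=(2\pi/\sqrt D)^k\sum\bar w^kw^{-j}|w|^{-s}|_{s=0}$, the sum being over nonzero $w\in z+\so$. Then
\[
S_{k,j}(\psi)=n^{k-j}\,\Omega^{-k-j}\sum_{z\in n^{-2}\so/\so}\psi(nz)K_{k,j}(z).
\]
So it suffices to prove both assertions for $K_{k,j}(z)/\Omega^{k+j}$ with $nz\in\so$.

Put $s_2=K_{0,2}(0)$ and let $\sigma$ be the Weierstrass function of $\so$. By \cite[Theorem 1.17]{BK}, the number $(-1)^{k+j-1}K_{k,j}(z)/k!$ is the coefficient of $u^{j-1}w^k$ in
\[
\exp\bigl(-s_2(z+u)w-2\pi\bar zw/\sqrt D\bigr)\,\frac{\sigma(z+u+w)}{\sigma(z+u)\sigma(w)} .
\]
Hence $K_{k,j}(z)$ is a universal polynomial of weight $k+j$, with rational coefficients, in $s_2,g_2,g_3$ and, if $z\notin\so$, in $\wp(z)$, $\wp'(z)$ and
\[
E_1(z)=(\sigma'/\sigma)(z)-s_2z-2\pi\bar z/\sqrt D .
\]
In particular $K_{0,2}(z)=\wp(z)+s_2$. Sum this over the $D$ classes $z\in(\sqrt{-D})^{-1}\so/\so$. The left-hand sides add up to $-Ds_2$, so $-2Ds_2=\sum_{z\ne0}\wp(z)$. It remains to treat $g_2$, $g_3$ and the torsion values of $E_1,\wp,\wp'$.

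Let $\varphi$ be one of the last three functions, of weight $w\in\{1,2,3\}$. For $\Lambda=\ZZ+\tau\ZZ$ and nonzero $z\in n^{-1}\Lambda/\Lambda$, the classical Fourier expansions show that $12n^w(2\pi i)^{-w}\varphi(z;\Lambda)$ is a holomorphic modular form of level $n$ with coefficients in $\ZZ[e^{2\pi i/n}]$. They also show that it is $\ll n^{O(1)}$ for reduced $\tau$. These forms are permuted by $\SL_2(\ZZ)$ and by Galois conjugation of the coefficients. Thus
\[
\prod_{z}\Bigl(X-\frac{(12n^w\varphi(z;\Lambda))^{12}}{\Delta(\Lambda)^w}\Bigr)\in\ZZ[J][X],
\]
where $J$ is the modular invariant. As $J(\so)$ is an algebraic integer, so is $12n^w\varphi(z;\so)/\Omega^w$.

The twelfth power of any conjugate of this number is a root of the same polynomial, specialised at a conjugate $J(\tau')$ of $J(\so)$. Here $\tau'$ is reduced of discriminant $-D$, so $\operatorname{Im}\tau'\le\sqrt D/2$ and $|\Delta(\tau')|\gg e^{-\pi\sqrt D}$. This bounds the conjugates. Finally, $g_2^3/\Delta$ and $g_3^2/\Delta$ are fixed linear polynomials in $J$ with rational coefficients, so the same conclusions hold for them.
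\end{proof}

\subsection{Eisenstein series}

Write $g_*=\rho(g)\circ(g^{-1})^*$ for the action of $g\in G$ on $V$-valued forms. For $v=ge_1$ put $\omega_v=g_*\omega$ and $y_v=y\circ g^{-1}$. These depend only on $v$. We have $g_*\omega_v=\omega_{gv}$ and $\omega_{tv}=t^{-n_1-2}\bar t^{\,n_2}\omega_v$. For $v=(x,t)$, $u=tz-x$ and $Q=|u|^2+|t|^2y^2$, we have $y_v=y/Q$ and
\begin{equation}\label{form}
\omega_v=\frac{(-1)^{n_1}}{Q^{n_1+2}}\,(\bar ty^2e_1+\bar uf)^{n_1}\,(\bar t\bar f-\bar u\bar e_1)^{n_2}\,(\bar u^2dz+2y\bar u\bar t\,dy-y^2\bar t^2d\bar z).
\end{equation}
For $v=e_2$ this follows by substituting $-\bar z/(|z|^2+y^2)$ for $z$ in $(-e_1+ze_2)^{n_1}\bar e_2^{\,n_2}dz$. The general case follows by translation, homogeneity and continuity.

For $\phi:F^2\to\ZZ$ of some level and $\operatorname{Re}s$ large, put
\[
E_\phi(s)=\sum_{v\neq0}\phi(v)\,y_v^s\,\omega_v .
\]
The numerator in \eqref{form} is antiholomorphic in $v$ of positive degree. So the coefficients of $E_\phi(s)$ are Epstein zeta functions with nonconstant harmonic polynomials, and are entire in $s$. Next,
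\[
dE_\phi(s)=s\sum\phi(v)\,y_v^s\,d\log y_v\wedge\omega_v .
\]
The last series is entire for the same reason: its numerators transform by a nontrivial character under $v\mapsto e^{i\vartheta}v$, so have no constant harmonic component. Therefore $E_\phi:=E_\phi(0)$ is closed. For $g\in\SL_2(F)$ we have $E_\phi=g_*E_{\phi\circ g}$.

By Poisson summation in $x$, the form $E_\phi(s)$ differs from its average over horizontal translations by a term which decays exponentially as $y\to\infty$, locally uniformly in $s$. In the average, the vectors with $t=0$ give a multiple of $y^s\omega$. For $t\neq0$ only the monomial free of $\bar u$ in \eqref{form} survives, and
\[
\int_\CC Q^{-n_1-2-s}\,du=\frac{\pi}{n_1+1+s}\,(|t|y)^{-2(n_1+1+s)} .
\]
These vectors therefore give a multiple of $y^{-s}\omega'$. Put $\varpi=(2\pi/\sqrt D)^{n_2}\Omega^{-n_1-n_2-2}$. For any $\phi$, the coefficient of $\omega$ in the average of $\varpi E_\phi$ is $S_{n_2,n_1+2}(\phi(\cdot,0))$. If $\phi$ is supported on $\so^2$ and periodic under $n\so^2$, the whole average is
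\begin{equation}\label{constant}
\varpi E^\infty_\phi=S_{n_2,n_1+2}(\phi(\cdot,0))\,\omega+\frac{(-1)^{n_1+1}}{(n_1+1)n^2}\,S_{n_2+1,n_1+1}\Bigl(\sum_{x\in\so/n\so}\phi(x,\cdot)\Bigr)\omega' .
\end{equation}

The constant terms have no $dy$ component. So the integral of $E_\phi(s)$ along the geodesic $\{z=0\}$ converges at both ends, and is entire in $s$. For $\operatorname{Re}s$ large we compute it termwise from \eqref{form}. The vectors with $xt=0$ do not contribute, and for the others
\[
\int_0^\infty\frac{2y^{2i+1+s}\,dy}{(|x|^2+|t|^2y^2)^{n_1+2+s}}=\frac{B(i+1+\frac s2,\,n_1-i+1+\frac s2)}{|t|^{2i+2+s}\,|x|^{2(n_1-i+1)+s}} ,
\]
where $B$ is Euler's beta function. Thus the coefficient of $e_1^ie_2^{n_1-i}\bar e_1^{\,n_2-k}\bar e_2^{\,k}$ in $\int_0^\infty\varpi E_\phi$ is
\begin{equation}\label{period}
\pm\frac{\varpi}{n_1+1}\binom{n_2}k\sum_{x,t\neq0}\phi(x,t)\,\frac{\bar x^{n_2-k}}{x^{n_1-i+1}}\,\frac{\bar t^{\,k}}{t^{i+1}}\,|xt|^{-s}\Big|_{s=0}.
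\end{equation}
Up to the factor $n_1+1$, this is an integral combination of products $S_{n_2-k,n_1-i+1}(\psi)\,S_{k,i+1}(\psi')$, where $\psi,\psi'$ have the same level as $\phi$.

\subsection{Denominators}

Let $\overline\ZZ\subset\CC$ be the ring of algebraic integers.

\begin{prop}\label{integral}
There is an integer $C$, depending only on $V$, with the following property. If $\phi:\so^2/n\so^2\to\ZZ$ is $\Gamma$-invariant, the class of $(CnD)^C\varpi E_\phi$ lies in the image of $H^1(\Gamma;L_F)\otimes_\so\overline\ZZ$.
\end{prop}

\begin{proof}
A primitive of $E_\phi$ extends continuously to the Borel--Serre boundary. Let $o$ be the point of the boundary plane at $\infty$ with coordinate $z=0$. For $g\in\SL_2(\so)$ and any $\phi:\so^2/n\so^2\to\ZZ$, put $I(g,\phi)=\int_o^{go}\varpi E_\phi$. Then
\begin{equation}\label{cocycle}
I(gg',\phi)=I(g,\phi)+\rho(g)I(g',\phi\circ g).
\end{equation}
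For invariant $\phi$, the restriction of $I(\cdot,\phi)$ to $\Gamma$ is a cocycle representing $\varpi E_\phi$.

Suppose that $g_{21}\ne0$, and let $z_1=g\infty=g_{11}/g_{21}$ and $z_2=g^{-1}\infty=-g_{22}/g_{21}$. We go from $o$ to $go$ through the boundary plane at $\infty$, then down the geodesic to $z_1$, then through the boundary plane at $z_1$. This gives
\[
I(g,\phi)=\int_0^{z_1}\varpi E_\phi^\infty-\rho(n(z_1))\int_0^\infty\varpi E_{\phi\circ n(z_1)}+\rho(g)\int_{z_2}^0\varpi E^\infty_{\phi\circ g}.
\]
The function $\phi\circ n(z_1)$ has level $n|g_{21}|^2$. The primitives of $\omega$ and $\omega'$ are fixed polynomials with rational coefficients. So \eqref{constant}, \eqref{period} and Lemma \ref{damerell} give
\[
(Cn|g_{21}|^2D)^C\,I(g,\phi)\in L_F\otimes_\so\overline\ZZ .
\]

To remove the dependence on $g$, fix a prime $p$. If $g_{21}$ is nonzero and prime to $p$, then $(CnD)^CI(g,\phi)$ is integral at all places above $p$. By \eqref{cocycle} the same holds for products of such matrices. Now any $g\in\SL_2(\so)$ is a product
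\[
g=\begin{pmatrix}x&-1\\1&0\end{pmatrix}g',\qquad g'_{21}=xg_{21}-g_{11}.
\]
Modulo each prime above $p$, at most one value of $x$ makes $g'_{21}$ vanish. So we can choose $x\in\so$ with $g'_{21}$ prime to $p$. As $p$ was arbitrary, $(CnD)^CI(g,\phi)\in L_F\otimes_\so\overline\ZZ$ for all $g$. We conclude by flatness of $\overline\ZZ$ over $\so$.
\end{proof}

For a fractional ideal $\mathfrak a$, let $\Phi(\mathfrak a)$ be the set of $\Gamma$-invariant functions $F^2\to\{0,1\}$ which are supported on $\mathfrak a\so^2$ and periodic under $N\mathfrak a\so^2$.

\begin{lem}\label{span}
The classes of the $E_\phi$, for $\phi\in\Phi(\frb)$ and $\frb\in\mathcal B$, span $H^1(\Gamma;V)$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{betaE}
\beta_j(E_\phi)=\sum_{t\in F^\times}\phi(tv_j)\,t^{-n_1-2}\,\bar t^{\,n_2},
\end{equation}
and the series converges absolutely because $n_1+2-n_2\ge3$. Let $W\subset\CC^{h'}$ be the span of the vectors $\beta(E_\phi)$ in question. Rescaling the argument of $\phi$ by $F^\times$ multiplies $\beta(E_\phi)$ by a nonzero scalar. So $W$ contains $\beta(E_\phi)$ for all $\phi\in\Phi(\mathfrak a)$ and all $\mathfrak a$.

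Fix an essential cusp $i$, and let $\phi$ be the indicator function of $\Gamma v_i+N\frb_i\so^2$. For an integral ideal $\mathfrak c$, the product $\phi_{\mathfrak c}$ of $\phi$ with the indicator function of $\mathfrak c\frb_i\so^2$ lies in $\Phi(\mathfrak c\frb_i)$. By M\"obius inversion, $\sum_{\mathfrak c}\mu(\mathfrak c)\phi_{\mathfrak c}$ is the indicator function of the vectors of content $\frb_i$ in the support of $\phi$.

These vectors form the orbit $\Gamma v_i$. Indeed, $\SL_2(\so)$ is transitive on vectors of content $\frb_i$, and an element fixing such a vector $v$ modulo $N\frb_i\so^2$ is congruent modulo $N$ to a unipotent element fixing $v$. So two such vectors which are congruent modulo $N\frb_i\so^2$ are $\Gamma(N)$-equivalent.

The series $\sum\mu(\mathfrak c)\beta(E_{\phi_{\mathfrak c}})$ converges absolutely, and its sum lies in $W$. Its $j$th coordinate is the sum of $t^{-n_1-2}\bar t^{\,n_2}$ over the $t$ with $tv_j\in\Gamma v_i$. This is $0$ for $j\neq i$. For $j=i$ it is $1$ or $2$, since $t=\pm1$ and the cusp is essential. Hence $W=\CC^{h'}$, and we conclude by \eqref{harder}.
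\end{proof}

\subsection{Proof of Proposition \ref{regulator}}

\subsubsection{Lower bound}
Transport a cocycle with values in $L_F$ by $g_j^{-1}$, and let $\xi$ be the result. For $z\in\{N,N\sqrt{-D}\}$ we have
\[
\xi(n(z))=\beta_j\int_0^z\omega+\beta'_j\int_0^z\omega'+(\rho(n(z))-1)x
\]
for some $\beta'_j\in\CC$ and $x\in V$. This linear system determines $\beta_j$. Its coefficients lie in $F$, with size and denominators at most $P^{O(1)}$. By \eqref{lattices} the left-hand sides have a common denominator at most $P^{O(1)}$. Cramer's rule gives integers $d_j\le P^{O(1)}$, independent of the cocycle, with $\mathcal L\subset\bigoplus_jd_j^{-1}\so$. Hence $\covol\mathcal L\ge P^{-O(h)}$.

\subsubsection{Upper bound}
The lattice $\mathcal L\subset F^{h'}$ is an $\so$-module of rank $h'$. If $\mathfrak J=\wedge^{h'}\mathcal L\subset F$ is its determinant ideal, then $\covol\mathcal L=\Nm(\mathfrak J)(\sqrt D/2)^{h'}$.

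By Lemma \ref{span}, choose $\phi_1,\dots,\phi_{h'}$ whose classes form a basis. Each is a function on $\so^2/n\so^2$ for some $n\le N\sqrt D$. Let $\xi_i$ be the multiple of $\varpi E_{\phi_i}$ given by Proposition \ref{integral}. Then
\[
\delta=\det(\beta_j(\xi_i))\in\mathfrak J\overline\ZZ,\qquad\delta\ne0 .
\]
By \eqref{betaE}, $\beta_j(\varpi E_{\phi_i})=S_{n_2,n_1+2}(\psi)$ for a function $\psi$ with values in $\{0,1\}$ and level at most $ND$. By Lemma \ref{damerell}, all conjugates of the entries $\beta_j(\xi_i)$ have modulus at most $P^{O(1)}$. So all conjugates of $\delta$ have modulus at most $h!\,P^{O(h)}\le P^{O(h)}$.

Let $E=F(\delta)$. The norm $\Nm_{E/F}\delta$ is a nonzero element of $\mathfrak J^{[E:F]}$. Hence
\[
\Nm(\mathfrak J)\le|\Nm_{E/F}\delta|^{2/[E:F]}\le P^{O(h)} ,
\]
which completes the proof. \qed

\section{Homology growth: manifolds}

We keep the notation of \ref{setup}. From now on $N$ is the norm of the level $\mathfrak n$ of $\Gamma$, the largest ideal with $\Gamma(\mathfrak n)\subset\Gamma$. We will deduce Theorem \ref{C} from the following estimate.

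\begin{theo}\label{quantitative}
Let $L$ be a $\Gamma$-invariant lattice with $k_0L_F\subset L\subset k_0^{-1}L_F$. Then both $\log|H_1(\Gamma;L)_\tors|$ and $\log|H^2(\Gamma;L)_\tors|$ are equal to
\[
-2t^{(2)}(V)\vol M+O\Bigl(\int_Me^{-c\inj_xM}dx+h\log P\Bigr).
\]
\end{theo}

\subsection{Applying M\"uller and Rochon's result}

Give $H^*(T_j;V)$ the $L^2$-metric at height one. Use the isomorphisms \eqref{harder} to transport the metrics of $\bigoplus H^1_-(T_j;V)$ and $\bigoplus H^2(T_j;V)$ to $H^1(\Gamma;V)$ and $H^2(\Gamma;V)$. Let $\tau$ be the Reidemeister torsion of the Borel--Serre compactification $\overline M$ for these metrics. Theorem 1.1 of \cite{MR1} states that
\begin{equation}\label{CM}
\log T_R(M;V)=\log\tau-c_Vh',
\end{equation}
where $c_V$ depends only on $V$. If $R_q$ is the covolume of the image of $H^q(\Gamma;L)$ in $H^q(\Gamma;V)$, then (see \cite[Section 1]{MR2})
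\begin{equation}\label{tau}
\tau^2=\frac{|H^1(\Gamma;L)_\tors|}{|H^2(\Gamma;L)_\tors|}\cdot\frac{R_2}{R_1}.
\end{equation}

In \cite{MR1} the heights are normalised by a base point, but \eqref{CM} holds for all choices. Indeed, multiplying the height at an essential cusp by $r$ multiplies the norms on $H^1_-(T_j;V)$ and $H^2(T_j;V)$ by $r^{-b}$ and $r^{-a}$. So $\log\tau$ changes by $-(a-b)\log r$. By the proof of Lemma \ref{cusp}, so does $\log T_R$.

\subsection{Proof of Theorem \ref{quantitative}}

The $G$-invariant bilinear form on $V$ is rational in the monomial basis. The pairing $\tr_{F/\QQ}(\langle\cdot,\cdot\rangle/\sqrt{-D})$ therefore identifies $L^*=\operatorname{Hom}(L,\ZZ)$ with a lattice satisfying the hypothesis, for a larger $k_0$ depending only on $V$ and the original $k_0$. Since $H_1(\Gamma;L)_\tors\cong H^2(\Gamma;L^*)_\tors$, it suffices to treat $H^2$.

A bounded subset of $\CC$ contains only finitely many imaginary quadratic integers. So for small $\eps_0$, independent of $F$, there is no closed geodesic shorter than $\eps_0$. By \eqref{lattices}, $\log\alpha_1(\Lambda_j)$ and $\log\covol\Lambda_j$ are $O(\log P)$. By Theorem \ref{A}, \eqref{CM} and \eqref{tau}, it remains to show that $|H^1(\Gamma;L)_\tors|$, $R_1$ and $R_2$ all lie between $P^{-O(h)}$ and $P^{O(h)}$.

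The matrices $n(N),n^-(N)\in\Gamma$ generate a Zariski-dense subgroup of $\SL_2(\RR)$. It has no nonzero fixed vector in $V$, because $n_1\ne n_2$. They act by integer matrices of size $N^{O(1)}$, so by Cramer's rule $(V/L)^\Gamma$ has order at most $(2N)^{O(1)}$. This group is $H^1(\Gamma;L)_\tors$. The same argument for $L^*$ gives, by duality,
\begin{equation}\label{H0}
|H_0(\Gamma;L)|\le(2N)^{O(1)} .
\end{equation}

For $R_1$, we have $\|\omega\|^2_{T_j}\asymp\covol\Lambda_j$, and $\beta(H^1(\Gamma;L))$ lies between $k_0\mathcal L$ and $k_0^{-1}\mathcal L$. So the claim follows from Proposition \ref{regulator}.

For $R_2$, use the exact sequence
\[
H^2(\overline M;L)\to\bigoplus_jH^2(T_j;L)\to H^3(\overline M,\pl\overline M;L)\cong H_0(\Gamma;L).
\]
By \eqref{H0} it suffices to estimate the covolume of $H^2(T_j;L)$ for each essential cusp. Integration over $T_j$ identifies its free part with the image of $\rho(g_j)^{-1}L$ under the coordinate of $e_2^{n_1}\bar e_2^{\,n_2}$. By \eqref{lattices} this image lies between $n\so$ and $n^{-1}\so$ for some $n\le P^{O(1)}$. A class with period $1$ has norm $\asymp(\covol\Lambda_j)^{-1/2}$, and the claim follows. \qed

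\subsection{Counting cusps}

We need a bound for $h$ which is uniform in the field; for a fixed field, compare \cite{Ra19}.

\begin{lem}\label{cusps}
We have $h\le2h_F\,[\SL_2(\so):\Gamma]\,N^{-1/14}$. Consequently $h\log P\ll(ND)^{-1/15}\vol M$.
\end{lem}

\begin{proof}
Let $\mathcal K=\SL_2(\widehat\so)$, with Haar measure of mass one. Let $H$ be the closure of $\Gamma$ in $\mathcal K$ and $U=n(\widehat\so)$. Put $\iota(k)=[kUk^{-1}:H\cap kUk^{-1}]$. Above each of the $h_F$ cusps of $\SL_2(\so)$ there are at most
\[
|H\bs\mathcal K/U|=[\mathcal K:H]\int_{\mathcal K}\frac{dk}{\iota(k)}
\]
cusps of $\Gamma$. After conjugating $H$, which does not change its level, we may assume that $\iota_0=\iota(1)$ is the minimum of $\iota$.

Let $\iota(k)=\iota_1$. Then $H$ contains $n(\iota_0\widehat\so)$ and $k\,n(\iota_1\widehat\so)k^{-1}$. Work in the completion at a prime where $k_{21}\ne0$. Put $z=k_{11}/k_{21}$ and $r=\iota_0\iota_1k_{21}^2$. Since $k\,n(x)k^{-1}=n(z)n^-(-k_{21}^2x)n(-z)$, the group $n(-z)Hn(z)$ contains $n(x)$ and $n^-(x)$ for all multiples $x$ of $r$. The identity
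\[
n(x)n^-(x')=n^-(x'/u)\operatorname{diag}(u,u^{-1})\,n(x/u),\qquad u=1+xx',
\]
shows that it contains the local principal congruence subgroup of level $r^2$. (If $r$ is a unit, this holds because elementary matrices generate.) So $H$ contains the one of level $r^2k_{21}^2$.

It follows that $(\iota_0\iota_1)^2k_{21}^6\in\mathfrak n\widehat\so$. Thus $k_{21}$ lies in an ideal $\mathfrak r$, depending only on $\iota_0$, $\iota_1$ and $\mathfrak n$, with $\Nm(\mathfrak r)^6\ge N/\iota_1^8$. The set $\{k:k_{21}\in\mathfrak r\}$ has measure at most $1/\Nm(\mathfrak r)$. For $X=N^{1/14}$ we get
\[
\int_{\mathcal K}\frac{dk}{\iota(k)}\le\frac1X+\sum_{\iota_1\le X}\iota_1^{1/3}N^{-1/6}\le2N^{-1/14}.
\]
The second assertion follows from $h_F\ll\sqrt D\log D$ and Humbert's formula, which gives $\vol M\gg D^{3/2}[\SL_2(\so):\Gamma]$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Since $\vol M_n\to\infty$, we have $ND\to\infty$. So $h\log P=o(\vol M_n)$ by Lemma \ref{cusps}.

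The sequence $M_n$ is BS-convergent to $\HH^3$. Along subsequences with $D\to\infty$ this holds because the Bianchi orbifolds themselves converge \cite{Ra17}. For a fixed field it follows from \cite[Theorem B]{Ra19}: the $R$-thin part has volume at most $e^{CR}(\vol M_n)^{1-\delta}$, with $C,\delta>0$ depending on $F$. Theorem \ref{quantitative} now gives the two limits.

For a fixed field, the same bound with $R$ a small multiple of $\log\vol M_n$ gives a power saving in $\int_{M_n}e^{-c\inj}$. Lemma \ref{cusps} gives one in $h\log P$, because $[\SL_2(\so):\Gamma]\le N^3$. \qed

\section{Homology growth: orbifolds}

We now prove Theorem \ref{D}. In this section constants may depend on $\Gamma_0$ and $L$.

\subsection{Reduction to an upper bound}

The group $\Gamma(3)$ is torsion-free, and we identify it with its image in $\PSL_2(\CC)$. The lattice $\Gamma_0$ lies in the commensurator $\mathrm{PGL}_2(F)$ of $\PSL_2(\so)$. So it has a normal subgroup $\Gamma_0'\subset\Gamma(3)$ which is a congruence subgroup, namely the core of a suitable principal one. Put $\Gamma_n'=\Gamma_n\cap\Gamma_0'$. Passing to a subsequence, we may assume that $Q=\Gamma_n/\Gamma'_n$ is a fixed subgroup of $\Gamma_0/\Gamma_0'$. Let $W_0$ be the quotient of $\ZZ[Q]$ by its invariants.

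\begin{prop}\label{upper}
For $W=\ZZ$ and $W=W_0$ we have
\[
\limsup_{n\to\infty}\frac{\log|H_1(\Gamma_n;L\otimes W)_\tors|}{\vol M_n}\le-2t^{(2)}(V)\operatorname{rk}W .
\]
\end{prop}

This implies the theorem. By Shapiro's lemma there is an exact sequence
\[
H_1(\Gamma_n;L)\to H_1(\Gamma_n';L)\to H_1(\Gamma_n;L\otimes W_0).
\]
The first map is rationally injective, so
\[
|H_1(\Gamma_n';L)_\tors|\le|H_1(\Gamma_n;L)_\tors|\cdot|H_1(\Gamma_n;L\otimes W_0)_\tors| .
\]
By Theorem \ref{C} the logarithm of the left-hand side is asymptotic to $-2t^{(2)}(V)|Q|\vol M_n$. As $\operatorname{rk}W_0=|Q|-1$, the case $W=W_0$ of the proposition gives the lower bound in Theorem \ref{D}. The case $W=\ZZ$ gives the upper bound.

\subsection{Proof of Proposition \ref{upper}}

Let $h$ be the number of cusps of $\Gamma_n'$ and $N$ the norm of its level. By Lemma \ref{cusps}, both $h\log N$ and $h\log h$ are $o(\vol M_n)$.

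Random $\Gamma_0$-conjugates of $\Gamma_n$ converge in law to the trivial subgroup. Indeed, those of $\Gamma_n'$ do by BS-convergence, so any limit law is an invariant probability measure on the countable set of finite subgroups of $\Gamma_0$. An atom of it is normalised by a subgroup of finite index, so is trivial.

\subsubsection{The chain complex}
Let $X\subset\HH^3$ be the cut locus of a $\Gamma_0$-invariant family of disjoint horoballs, one at each cusp. It is a contractible cocompact $2$-complex, which we subdivide so that stabilisers fix cells pointwise. Let $\mathcal C_*$ be the complex $C_*(X)\otimes_{\Gamma_n}(L\otimes W)$ modulo torsion.

Only $o(\vol M_n)$ orbits of cells have a nontrivial stabiliser in $\Gamma_n$, and these stabilisers have bounded order. By the equivariant spectral sequence, the kernel of $H_1(\Gamma_n;L\otimes W)\to H_1(\mathcal C)$ has order $e^{o(\vol M_n)}$. So it suffices to bound $|H_1(\mathcal C)_\tors|$.

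Attach to each cell of $X$, equivariantly for $\Gamma_0$, a Hermitian norm on $V$ for which $L$ has covolume one. Give $W\otimes\RR$ a $Q$-invariant norm for which $W$ has covolume one. The lattices $\mathcal C_q$ then have covolume $e^{o(\vol M_n)}$. Write $\det'$ for the product of the nonzero singular values of a real linear map. Comparing the covolumes of cycles and boundaries gives
\[
|H_1(\mathcal C)_\tors|=\frac{\det'\pl_2}{\det'\pl_1}\cdot\frac{|H_0(\mathcal C)|\,\covol H_1(\mathcal C)}{\covol H_2(\mathcal C)}\cdot\frac{\covol\mathcal C_0\,\covol\mathcal C_2}{\covol\mathcal C_1},
\]
where the covolumes of homology refer to the free parts, with the induced metrics.

\subsubsection{The regulators}
The module $W$ is a quotient of $\ZZ[Q]$. So $|H_0(\mathcal C)|\le(2N)^{O(1)}$ by \eqref{H0}, and $H_q(\mathcal C)\otimes\RR$ is a quotient of $H_q(\Gamma_n';V)$, of dimension $O(h)$. Nonzero vectors of $\mathcal C_2$ have norm $\gg1$, so Minkowski's theorem gives $\covol H_2(\mathcal C)\ge(2h)^{-O(h)}$.

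By the dual of \eqref{harder}, $H_1(\Gamma_n';V)$ is spanned by classes coming from the cusps. Each cusp is a $\Gamma_0'$-translate of one of finitely many, and $\Gamma_0'$ preserves $\Gamma(N)$, $L$ and the norms. For one of these cusps, let $u_1,u_2$ generate its stabiliser in $\Gamma_0'$. They are unipotent, so $u_i^N\in\Gamma(N)$.

By Cramer's rule, $H_1(\langle u_1^N,u_2^N\rangle;V)$ is spanned by cycles $[u_1^N]\otimes x_1+[u_2^N]\otimes x_2$ with $x_i\in L$ of size $N^{O(1)}$. These are carried by edge paths of length $O(N)$, along which the norms on $V$ vary by a factor $N^{O(1)}$. So $H_1(\mathcal C)\otimes\RR$ is spanned by integral cycles of norm $N^{O(1)}$, and Hadamard's inequality gives $\covol H_1(\mathcal C)\le N^{O(h)}$. Hence
\[
\log|H_1(\mathcal C)_\tors|\le\log\det{}'\pl_2-\log\det{}'\pl_1+o(\vol M_n).
\]

\subsubsection{The determinants}
Let $\delta_q$ be the logarithm of the Fuglede--Kadison determinant of $\pl_q$ on the $\ell^2$-chains of $X$, per unit volume of the quotient, with coefficients in the real vector space $V$. Wa\ss ermann \cite{Wa} proves that, for an odd-dimensional hyperbolic manifold of finite volume and a representation of the ambient group, the topological $L^2$-torsion is defined and equals the analytic one. We apply this to the manifold $\Gamma_0'\bs\HH^3$, of which $\Gamma_0'\bs X$ is a spine. It gives that the $\ell^2$-complex is acyclic and that
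\[
\delta_2-\delta_1=-2t^{(2)}(V).
\]
The factor $2$ comes from taking determinants over $\RR$.

The operators $\pl_q$ are uniformly bounded and local. So the spectral measures of $\pl_1\pl_1^*$ and $\pl_2^*\pl_2$, divided by $\vol M_n$, converge weakly to $\operatorname{rk}W$ times their $\ell^2$ counterparts.

The spectrum of $\pl_1\pl_1^*$ is bounded away from zero uniformly in $n$. Otherwise there would be almost invariant vectors in $V^*\otimes\operatorname{Ind}_{\Gamma_n}^{\Gamma_0}(W\otimes\RR)$. An ultralimit would then give a nonzero $\Gamma_0$-map from $V$ to a unitary representation. This is impossible, as $V$ is irreducible and $\rho(\Gamma_0)$ is unbounded. Thus $\log\det'\pl_1/\vol M_n\to\delta_1\operatorname{rk}W$.

For $\pl_2$, we have $\dim\ker\pl_2=O(h)=o(\vol M_n)$. Bound $\log\lambda$ above by the continuous function $\log\max(\lambda,\eta)$, let $n\to\infty$, and then let $\eta\to0$. This gives $\limsup\log\det'\pl_2/\vol M_n\le\delta_2\operatorname{rk}W$, and the proposition follows. \qed

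\begin{thebibliography}{99}

\bibitem{7S} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. 185 (2017).

\bibitem{BK} K.~Bannai and S.~Kobayashi, \emph{Algebraic theta functions and the $p$-adic interpolation of Eisenstein--Kronecker numbers}, Duke Math. J. 153 (2010).

\bibitem{BCG} N.~Bergeron, P.~Charollois and L.~Garc\'ia, \emph{Eisenstein cohomology classes for $\mathrm{GL}_N$ over imaginary quadratic fields}, J. reine angew. Math. 797 (2023).

\bibitem{BV} N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

\bibitem{Be} T.~Berland, \emph{Asymptotic behaviour of analytic torsion and cohomological torsion for $\QQ$-rank $1$ arithmetic groups}, arXiv:2604.22711.

\bibitem{Br} R.~Branchereau, \emph{An upper bound on the denominator of Eisenstein classes in Bianchi manifolds}, arXiv:2305.11341.

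\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem{Du} Z.~Du, \emph{Algebraic Eisenstein classes for $\mathrm{GL}_n$ with applications to the Bianchi case}, arXiv:2610.08375.

\bibitem{Ha} G.~Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\mathrm{GL}_2$}, Invent. Math. 89 (1987).

\bibitem{Ito} H.~Ito, \emph{A function on the upper half space which is analogous to the imaginary part of $\log\eta(z)$}, J. reine angew. Math. 373 (1987).

\bibitem{KS} G.~Kings and J.~Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. 202 (2025).

\bibitem{Le} T.~L\^e, \emph{Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier 68 (2018).

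\bibitem{MFP} P.~Menal-Ferrer and J.~Porti, \emph{Higher-dimensional Reidemeister torsion invariants for cusped hyperbolic 3-manifolds}, J. Topol. 7 (2014).

\bibitem{Mu} W.~M\"uller, \emph{The asymptotics of the Ray--Singer analytic torsion of hyperbolic 3-manifolds}, in Metric and Differential Geometry, Progr. Math. 297, Birkh\"auser, 2012.

\bibitem{MP} W.~M\"uller and J.~Pfaff, \emph{The analytic torsion and its asymptotic behaviour for sequences of hyperbolic manifolds of finite volume}, J. Funct. Anal. 267 (2014).

\bibitem{MR1} W.~M\"uller and F.~Rochon, \emph{Analytic torsion and Reidemeister torsion of hyperbolic manifolds with cusps}, Geom. Funct. Anal. 30 (2020); arXiv:1903.06199.

\bibitem{MR2} W.~M\"uller and F.~Rochon, \emph{Exponential growth of torsion in the cohomology of arithmetic hyperbolic manifolds}, Math. Z. 298 (2021); arXiv:1903.06207.

\bibitem{Pf14} J.~Pfaff, \emph{Exponential growth of homological torsion for towers of congruence subgroups of Bianchi groups}, Ann. Global Anal. Geom. 45 (2014).

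\bibitem{Ra12} J.~Raimbault, \emph{Asymptotics of analytic torsion for hyperbolic three--manifolds}, Comment. Math. Helv. 94 (2019); arXiv:1212.3161.

\bibitem{Ra19} J.~Raimbault, \emph{Analytic, Reidemeister and homological torsion for congruence three--manifolds}, Ann. Fac. Sci. Toulouse Math. 28 (2019); arXiv:1307.2845.

\bibitem{Ra17} J.~Raimbault, \emph{On the convergence of arithmetic orbifolds}, Ann. Inst. Fourier 67 (2017); arXiv:1311.5375.

\bibitem{Sc} R.~Sczech, \emph{Dedekindsummen mit elliptischen Funktionen}, Invent. Math. 76 (1984).

\bibitem{Wa} B.~Wa\ss ermann, \emph{The $L^2$-torsion for representations of hyperbolic lattices}, arXiv:2012.00380.

\end{thebibliography}

\end{document}
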